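\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand\cc{\mathbb C}
\newcommand\qq{\mathbb Q}
\newcommand\KK{\mathbb K}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fsl{\mathfrak{sl}_2}
\newcommand\e{\mathrm e}
\newcommand\ii{\mathrm i}
\newcommand\dd{\mathrm d}

\begin{document}
\title{Which Schr\"odinger operators are solvable\\ in terms of special functions?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all one-dimensional Schr\"odinger operators with an analytic, possibly complex potential whose eigenfunctions can be written in closed form for uncountably many energies. A closed form may involve arbitrary holonomic functions of one or several variables, integrals, compositions and implicit functions. It may depend on the energy in any way. We prove that such an operator is either finite-gap, or comes from a Sturm--Liouville operator with algebraic coefficients by a Liouville transformation and finitely many Darboux transformations. The converse also holds. If the potential is meromorphic in the plane, then it is finite-gap or a Darboux transform of a rational, trigonometric or elliptic function. If it stays solvable when multiplied by an arbitrary coupling constant, then the Liouville transformation alone suffices. As an application, the Yukawa, Gaussian, logarithmic and Wannier--Stark potentials cannot be solved by any such formula.

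\medskip\noindent
\textbf{MSC2020:} 81Q80; 34L40; 34M15; 12H05; 33C05
\end{abstract}

\tableofcontents

\section{Introduction}

Let $V$ be a meromorphic function on a disc in $\cc$, for instance the continuation of an analytic potential on an interval. We study the operator
\begin{equation}
L:=-\partial_x^2+V(x),
\end{equation}
called a \emph{Hamiltonian} for short, and its eigenequation
\begin{equation}\label{eigen}
(L-\lambda)\psi=0,\qquad\lambda\in\cc.
\end{equation}
No boundary conditions are imposed. Green functions of closed realizations of $L$ are built from pairs of solutions of \eqref{eigen}, so explicit Green functions amount to explicit solutions.

Derezi\'nski and Karimi \cite{DK} computed the Green functions of nine families of Hamiltonians. Each family arises from the hypergeometric equation by a Liouville transformation. The same method applies to the confluent equation \cite{DL}, to the Heun equation, and to any other second order equation with algebraic coefficients. Two further sources of solvable Hamiltonians are known: Darboux transformations and finite-gap integration.

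We prove that there is no fourth source. We assume nothing about the shape of the potential, and we do not prescribe the shape of the formula. The rest of the introduction contains the definitions and the statements. The proofs are given in the later sections.

\subsection{Closed forms}

A holomorphic function $\Phi(z_1,\dots,z_m)$ is called \emph{holonomic} if its partial derivatives of all orders span a finite-dimensional space over $\cc(z_1,\dots,z_m)$. Examples are the algebraic functions, $\exp$, $\log$, all ${}_pF_q$, the Heun functions and their confluent forms, abelian integrals, and the Appell and Lauricella functions.

Finitely many holonomic functions can always be viewed as entries of one invertible matrix $Y$ satisfying
\begin{equation}\label{holo}
\dd Y=AY,\qquad \dd A=A\wedge A,
\end{equation}
where $A$ is a matrix of rational 1-forms. We use them only away from the poles of $A$.

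\begin{definition}\label{closed}
Let $\cU$ be a set of meromorphic functions on a disc. A function has a \emph{closed form over $\cU$} if, on some smaller disc, it can be obtained from $\cU$ and from constants by finitely many of the following operations:
\begin{enumerate}
\item[(a)] arithmetic operations and differentiation;
\item[(b)] integration;
\item[(c)] solving holonomic equations. That is, let $z_{k+1}(x),\dots,z_m(x)$ be already constructed and let $\Phi_1,\dots,\Phi_k$ be holonomic. We may adjoin holomorphic functions $z_1(x),\dots,z_k(x)$ such that
\begin{equation}\label{impl}
\Phi_i\big(z(x)\big)=0\quad(i=1,\dots,k),\qquad
\det\big[\partial_j\Phi_i\big(z(x)\big)\big]_{i,j\le k}\neq0.
\end{equation}
\end{enumerate}
\end{definition}

Operation (c) includes substitution into a holonomic function, through the equation $z_1-\Phi(z_2,\dots,z_m)=0$. It also produces inverse functions, such as the elliptic functions, the modular function and the Lambert function.

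\begin{definition}\label{solv}
$L$ is \emph{exactly solvable} if, possibly on a smaller disc, there is a countable set $\cU$ such that for uncountably many $\lambda$ the equation \eqref{eigen} has a nonzero solution with a closed form over $\cU$.
\end{definition}

The set $\cU$ is arbitrary, but it does not depend on $\lambda$. The special functions, their parameters, their arguments and the length of the formula may all depend on $\lambda$. Countably many energies would not give a meaningful notion, since their eigenfunctions could be put into $\cU$.

\subsection{Three constructions}

\begin{enumerate}
\item \textbf{Algebraic Hamiltonians.} We call $L$, and also $V$, \emph{algebraic} if $V$ and $V'$ satisfy a nontrivial polynomial relation with constant coefficients. The Liouville form of a Sturm--Liouville operator with algebraic coefficients has this property. Conversely, if $V$ is not constant and $V'=p(V)$ with an algebraic function $p$, then the substitution $v=V(x)$ gives
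\begin{equation}\label{SL}
L=-p(v)\partial_v\,p(v)\partial_v+v.
\end{equation}
All Hamiltonians of \cite{DK,DL} are algebraic, and so are those of Natanzon \cite{Na}.

\item \textbf{Darboux transformations.} Let $w'+w^2=V-\lambda_0$ with $\lambda_0\in\cc$. Then $\partial_x-w$ intertwines $L$ with the Hamiltonian whose potential is $V-2w'$. We call $w$ the \emph{superpotential}. The inverse transformation has superpotential $-w$. A \emph{Darboux transform} of $L$ is the result of finitely many such steps, possibly none.

\item \textbf{Finite-gap Hamiltonians.} Products of two solutions of \eqref{eigen} are annihilated by
\begin{equation}
\cB_\lambda:=\partial_x^3-4(V-\lambda)\partial_x-2V'.
\end{equation}
There are universal polynomials $R_j$ in $V,V',\dots$, the \emph{Gelfand--Dickey polynomials}, with
\begin{equation}\label{GD}
R_0=1,\qquad 4R_{j+1}'=-\cB_0R_j,\qquad
R_j=4^{-j}\tbinom{2j}{j}V^j+\text{terms of degree}<j,
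\end{equation}
see \cite{GH}. We call $L$ \emph{finite-gap} if the functions $R_0,R_1,\dots$ are linearly dependent over $\cc$. In other words, $V$ solves a stationary equation of the KdV hierarchy.
\end{enumerate}

\subsection{Results}

We write $\cc\langle V\rangle$ for the field of rational expressions in $V,V',V'',\dots$.

\begin{theorem}\label{main}
The following conditions are equivalent:
\begin{enumerate}
\item[(1)] $L$ is exactly solvable.
\item[(2)] For every $\lambda$, every solution of \eqref{eigen} has a closed form over $\{V\}$.
\item[(3)] $L$ is finite-gap, or $L$ is a Darboux transform of an algebraic Hamiltonian.
\end{enumerate}
If they hold and $L$ is not finite-gap, then the algebraic potential and all superpotentials in (3) can be chosen in $\cc\langle V\rangle$.
\end{theorem}

The last statement makes the theorem easy to apply. Here are three consequences.

\begin{corollary}\label{mero}
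Let $V$ be meromorphic on $\cc$. Then $L$ is exactly solvable if and only if it is finite-gap, or $V$ is a Darboux transform of a rational function of $x$, of a rational function of $\e^{ax}$ with $a\in\cc$, or of an elliptic function.
\end{corollary}

\begin{corollary}\label{coupling}
The Hamiltonian $-\partial_x^2+\kappa W$ is exactly solvable for uncountably many $\kappa\in\cc$ if and only if $W$ is an algebraic potential.
\end{corollary}

\begin{corollary}\label{examples}
Let $\alpha\in\cc\setminus\qq$. None of the following potentials is exactly solvable:
\[
\frac{\e^{-x}}{x},\qquad \e^{-x^2},\qquad \log x,\qquad x^\alpha,\qquad x+\cos x,\qquad \cos x+\cos\alpha x .
\]
\end{corollary}

We can also say what happens when the special functions are prescribed. Let $\cS$ be a set of equations $f''=Q(z)f$ with algebraic $Q$, for instance all hypergeometric and confluent equations in canonical form. A closed form is \emph{of type $\cS$} if each $\Phi_i$ in \eqref{impl} is a polynomial in the $z_j$, the $\e^{z_j}$, and values $f(z_j)$, $f'(z_j)$ of solutions of equations from $\cS$.

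\begin{theorem}\label{typeS}
Suppose that $L$ is not finite-gap. Let $\cU$ be countable, and suppose that for all $\lambda$ in an uncountable set $\Sigma$ the equation \eqref{eigen} has a nonzero solution with a closed form of type $\cS$ over $\cU$. Let $\tilde L=-\partial_x^2+\tilde V$ be the algebraic Hamiltonian given by the last statement of Thm \ref{main}. Then, for all but countably many $\lambda\in\Sigma$, the general solution of $(\tilde L-\lambda)\psi=0$ is
\begin{equation}\label{ansatz}
\psi=a\,f(z)+b\,f'(z),
\end{equation}
where $f$ is the general solution of one equation from $\cS$, and $a,b,z$ are algebraic functions of $\tilde V$.
\end{theorem}

Thus nested or implicit formulas are never needed. One may take for $\cS$ the eigenequations of a second family of algebraic Hamiltonians, written as in \eqref{SL} and brought to canonical form. The theorem then gives a converse to the transmutation identities of \cite{DK}: if one family can be solved through the other, then this can be done by an algebraic change of variable and a first order operator.

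We do not list the algebraic Hamiltonians for which \eqref{ansatz} holds with a given $\cS$. After Thm \ref{typeS} this is a question about algebraic curves only.

\subsection{Comparison with literature and historic remarks}

Earlier classifications of solvable potentials fix in advance either the formula or the class of potentials.

The first approach is that of Natanzon \cite{Na}, Milson \cite{Mi} and Derezi\'nski--Wrochna \cite{DW}. They take one function of hypergeometric type, a prefactor, and a change of variable independent of the energy. The Heun equation is treated in this way in \cite{BWN}. This ansatz misses some solvable potentials, such as general supersymmetric partners \cite{CKS} and the potential of Ishkhanyan \cite{Is}, whose eigenfunctions are combinations of two hypergeometric functions.

The second approach uses differential Galois theory. Acosta-Hum\'anez, Morales-Ruiz and Weil \cite{AMW} study Liouvillian eigenfunctions and their behavior under Darboux transformations. Combot \cite{Co} classifies the rational potentials solvable by means of rigid equations. Rational potentials are algebraic in our sense, so his problem begins where Thm \ref{main} ends.

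For arbitrary potentials, the closest result known to us is due to Drach \cite{Dr}, see also \cite{Br}. It says that \eqref{eigen} is solvable by quadratures for a variable energy exactly in the finite-gap case. We reprove the form we need in Lemma \ref{fg}(3). To our knowledge, Thm \ref{main} is the first characterization of this kind that admits special functions.

Several ideas in the proof are borrowed. The use of K\"ahler differentials to study functional relations is due to Ax \cite{Ax}. Forms with values in a Lie algebra were used for this purpose by Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, and Sect. \ref{critical} is in their spirit. Implicit formulas were treated by Risch \cite{Ri} for elementary integrals. Thm \ref{typeS} is related to Singer's work \cite{Si} on solving linear equations by second order ones. The slope in Sect. \ref{slopes} is a version of the spectral norm of \cite{Ke}. Simplifying a potential by successive Darboux transformations is a method familiar from \cite{DG}. Finally, we rely on the structure theorem for flat connections of rank two due to Corlette--Simpson \cite{CS} and Loray--Pereira--Touzet \cite{LPT}.

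\subsection{Plan of the paper}

Sect. \ref{prelim} collects the algebraic tools. The proof of Thm \ref{main} has two halves. In Sect. \ref{first} we show that a closed form forces the eigenequation to extend to a flat connection, which differentiates in all directions of the field $\cc\langle V\rangle$ and is rational in the energy. In Sect. \ref{second} we remove the poles of this connection in the energy by Darboux transformations. A connection without such poles belongs to an algebraic Hamiltonian. The remaining results are proved in Sect. \ref{appl}.

Appendix \ref{appLie} contains a lemma on Lie algebras. Appendix \ref{appLPT} states the result of \cite{LPT} in the form we use.

\section{Preliminaries}\label{prelim}

\subsection{Differential fields and forms}

The derivation of a differential field is written $\partial f=f'$. Its field of constants is always $\cc$, except for the fields containing the indeterminate $E$ introduced in Sect. \ref{indet}. A bar denotes the algebraic closure. All derivations vanish on $\cc$. For Picard--Vessiot extensions see \cite{PS}.

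A \emph{module} over a differential field $K$ is a $K$-vector space, of any dimension, with an additive map $n\mapsto n'$ obeying the Leibniz rule. An element with $n'=0$ is \emph{horizontal}. Horizontal elements that are linearly independent over $\cc$ are linearly independent over $K$.

A module is \emph{unipotent} if it has a finite flag of submodules whose successive quotients are each spanned by one horizontal element. This property passes to submodules, quotients and extensions. We call a module \emph{nil} if all its finite-dimensional submodules are unipotent. A module spanned by horizontal elements is nil, and an extension of nil modules is nil.

\begin{lemma}\label{base}
Let $N$ be a module over $K$, and let $K\subset F$. Every finite-dimensional submodule $P\subset F\otimes_KN$ lies in $F\otimes_KN_0$ for some finite-dimensional submodule $N_0\subset N$. In particular, if $N$ is nil, then so is $F\otimes_KN$.
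\end{lemma}

\begin{proof}
Let $N_0$ be the smallest subspace with $P\subset F\otimes N_0$. The map $N_0\to N/N_0$ given by $n\mapsto n'$ is $K$-linear, and its $F$-linear extension vanishes on $P$. By minimality it is zero.
\end{proof}

Let $\Omega_K$ be the space of K\"ahler differentials of $K$ over $\cc$. A derivation $D$ acts on forms by contraction $\iota_D$, written $\alpha(D)$ for 1-forms, and by the Lie derivative $\cL_D=\dd\iota_D+\iota_D\dd$. Setting $\alpha':=\cL_\partial\alpha$ makes $\Omega_K$ and $\Lambda^2\Omega_K$ into modules. We have
\begin{equation}\label{contr}
\alpha(D)'=\alpha'(D)+\alpha([\partial,D]).
\end{equation}
For $K\subset F$ there is an exact sequence of modules
\begin{equation}\label{exact}
0\to F\otimes_K\Omega_K\to\Omega_F\to\Omega_{F/K}\to0.
\end{equation}
Elements of $F$ are algebraically dependent over $K$ if and only if their differentials are linearly dependent in $\Omega_{F/K}$. In particular,
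\begin{equation}\label{algcrit}
V\text{ is an algebraic potential}\iff \dd V\wedge\dd V'=0.
\end{equation}

\subsection{Lax forms}

Let $V\in K$. The eigenequation is equivalent to the system $\Psi'=U[V-\lambda]\Psi$, where
\[
U[q]:=\begin{pmatrix}0&1\\q&0\end{pmatrix}.
\]
The lines invariant under $\partial-U[q]$ are those spanned by a vector $(1,\sigma)$ with
\begin{equation}\label{ric}
\sigma'+\sigma^2=q.
\end{equation}
We say that $L-\lambda$ is \emph{irreducible over $K$} if \eqref{ric} with $q=V-\lambda$ has no solution in $\bar K$.

Suppose that $r\neq0$ and $\cB_\lambda r=0$. Then $c:=r'^2-2rr''+4(V-\lambda)r^2$ is a constant, and
\begin{equation}\label{sigma}
\sigma=\frac{r'+\sqrt c}{2r}
\end{equation}
solves \eqref{ric} with $q=V-\lambda$.

\begin{lemma}\label{unique}
Let $L-\lambda$ be irreducible over $K$, and let $N$ be a nil module over $K$. Then $\cB_\lambda$ is injective on $N$.
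\end{lemma}

\begin{proof}
Let $\cB_\lambda b=0$ and $b\neq0$. The span of $b,b',b''$ is a unipotent submodule, so it has a nonzero homomorphism to $K$. The image $r$ of the generator $b$ is nonzero and $\cB_\lambda r=0$. Now \eqref{sigma} contradicts irreducibility.
\end{proof}

A matrix $\cA$ of 1-forms is \emph{flat} if $\dd\cA=\cA\wedge\cA$. Flatness is preserved by the gauge transformations $G\cdot\cA:=\dd G\,G^{-1}+G\cA G^{-1}$.

A \emph{Lax form for $q$} is a flat traceless $2\times2$ matrix $\cA$ with $\cA(\partial)=U:=U[q]$. Contracting the flatness condition with $\partial$ gives
\begin{equation}\label{lax}
\cA'=\dd U+[U,\cA].
\end{equation}
Let $\theta$ be the upper right entry of a traceless $\cA$. Comparing entries, we see that \eqref{lax} is equivalent to the two equations
\begin{gather}
\cA=\cA[q,\theta]:=\begin{pmatrix}-\frac12\theta'&\theta\\ q\theta-\frac12\theta''&\frac12\theta'\end{pmatrix},\label{Aq}\\
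\theta'''-4q\theta'-2q'\theta=-2\dd q.\label{theta}
\end{gather}
For $q=V-\lambda$ the second one reads $\cB_\lambda\theta=-2\dd V$.

\subsection{The energy as an indeterminate}\label{indet}

Let $K$ be algebraically closed, let $E$ be an indeterminate, and set $\KK:=\overline{K(E)}$. Every derivation $D$ of $K$, including $\partial$, extends uniquely to $\KK$ with $DE=0$. Forms over $\KK$ are taken relative to $\cc(E)$. Thus $\dd E=0$, and 1-forms are elements of $\KK\otimes_K\Omega_K$.

Fix $\lambda\in\cc\cup\{\infty\}$, and put $\epsilon:=E-\lambda$, resp. $\epsilon:=1/E$. We can embed $\KK$ into the field of Puiseux series in $\epsilon$ over $K$, where derivations act on the coefficients. Let $\nu(f)$ be the lowest exponent in the series of $f$, with $\nu(0)=\infty$. For every derivation $D$ of $K$,
\begin{equation}\label{val}
\nu(Df)\ge\nu(f')\ge\nu(f).
\end{equation}
Indeed, a coefficient killed by $\partial$ is a complex number, so it is killed by $D$.

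\begin{lemma}\label{transfer}
Let $K$ have countable transcendence degree over $\cc$, and let $S\subset K$ be countable. For all but countably many $\lambda\in\cc$ there is a homomorphism of differential fields $\jmath:K\to\KK$ that fixes $S$, sends $\lambda$ to $E$, and maps $\cc$ into $\overline{\cc(E)}$.
\end{lemma}

\begin{proof}
Choose a countable differential subfield $K_*\subset K$ containing $S$ and a transcendence basis over $\cc$. Let $k:=K_*\cap\cc$. The fields $K_*$ and $\cc$ are linearly disjoint over $k$, by the Wronskian criterion.

Let $\lambda$ be transcendental over $k$, and complete it to a transcendence basis $\{\lambda\}\cup B$ of $\cc$ over $k$. This set is then a transcendence basis of $K$ over $K_*$. Let $\jmath$ fix $K_*(B)$ and send $\lambda$ to $E$. Any extension of $\jmath$ to $K$ commutes with $\partial$, because derivations extend uniquely to algebraic extensions.
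\end{proof}

The map $\jmath$ acts on forms by $f\,\dd g\mapsto\jmath(f)\,\dd\jmath(g)$. It turns an identity at the single energy $\lambda$ into an identity for the indeterminate $E$.

\subsection{Hamiltonians that are not finite-gap}

\begin{lemma}\label{fg}
Suppose that $L$ is not finite-gap. Let $K$ be a differential field containing $V$, and let $N$ be a module over $K$.
\begin{enumerate}
\item[(1)] If $b\in K(E)\otimes_KN$ and $\cB_Eb\in N$, then $b\in\cc(E)\otimes_\cc N$.
\item[(2)] $\cB_E$ is injective on $K(E)\otimes_KN$.
\item[(3)] If $K$ is algebraically closed, then $\sigma'+\sigma^2=V-E$ has no solution in $\KK$.
\item[(4)] If $K$ has countable transcendence degree, then $L-\lambda$ is irreducible over $K$ for all but countably many $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $p\in K[E]$ be monic and irreducible, with $p'\neq0$. Since $\deg p'<\deg p$, the derivation raises the order of a pole at $p$ by exactly one. So a pole of $b$ at $p$ would give a pole of $\cB_Eb$. Hence the denominator of $b$ can be taken in $\cc[E]$.

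(2) Let $\cB_Eb=0$ and $b\neq0$. By (1) we may assume that $b=\sum_{j=0}^nb_jE^{n-j}$ with $b_j\in N$ and $b_0\neq0$. Put $b_{n+1}:=0$. The equation means that
\begin{equation}\label{rec}
b_0'=0,\qquad 4b_{j+1}'=-\cB_0b_j\quad(0\le j\le n).
\end{equation}
By \eqref{GD} and induction, $b_j=\sum_{i\le j}R_{j-i}c_i$ with horizontal $c_i$ and $c_0=b_0$. In particular $\sum_{i\le n+1}R_{n+1-i}c_i=0$. Expand the $c_i$ in a $\cc$-basis of their span that starts with $c_0$. The coefficient of $c_0$ is a nontrivial linear relation between the $R_j$. This is a contradiction.

(3) Expand at $E=\infty$. By \eqref{val}, every solution begins with $\pm\sqrt{-E}$, so it does not belong to $K(E)$. The difference $\delta$ of two solutions satisfies $\delta'+(\sigma_1+\sigma_2)\delta=0$. By \eqref{val}, two solutions with the same leading term therefore coincide. So a solution $\sigma_+\in\KK$ has exactly one other conjugate $\sigma_-$ over $K(E)$.

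The element $b:=(\sigma_+-\sigma_-)^{-1}$ satisfies $\cB_Eb=0$. Its square lies in $K(E)$ and begins with $-1/(4E)$. Hence, up to a complex factor, $b=\prod_j(E-f_j)^{m_j}$ with distinct $f_j\in K$ and $2m_j\in\mathbb Z$. The coefficient of $(E-f_j)^{-3}$ in $b^{-1}\cB_Eb$ is $-m_j(m_j-1)(m_j-2)f_j'^3$. So $m_j$ is an integer unless $f_j$ is constant. Dropping the factors with constant $f_j$, we get a nonzero solution in $K(E)$. This contradicts (2).

(4) Apply (3) and Lemma \ref{transfer} to $\bar K$.
\end{proof}

\section{From a closed form to a Lax form}\label{first}

This section is devoted to the following statement.

\begin{proposition}\label{P1}
Let $L$ be exactly solvable and not finite-gap. Then there is a Lax form for $V-E$ with entries in $\cc(E)\otimes_\cc\Omega_{\cc\langle V\rangle}$.
\end{proposition}

\subsection{The tower of a closed form}\label{tower}

We first fix a base field that does not depend on the energy. Let $K_0$ be the differential field generated over $\cc$ by $V$ and $\cU$. Let $N$ be the sum of all finite-dimensional submodules of $\Omega_{K_0}$. It has countable dimension. By a sequence of Picard--Vessiot extensions we adjoin fundamental matrices $Z$ for an increasing sequence of finite-dimensional submodules exhausting $N$. Let $K$ be the algebraic closure of the result. It has countable transcendence degree.

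The module $K\otimes N$ is spanned by horizontal elements, so $K\otimes\Omega_{K_0}$ is nil by Lemma \ref{base}. The module $\Omega_{K/K_0}$ is spanned by the entries of the matrices $Z^{-1}\dd Z$, which are horizontal. By \eqref{exact},
\begin{equation}
\Omega_K\text{ is nil}.
\end{equation}

Now let $\psi\neq0$ be a solution of \eqref{eigen} with a closed form over $\cU$. Its construction takes place in the field $M\supset K_0$ of meromorphic functions on some disc. By the existence and uniqueness of Picard--Vessiot extensions, $K$ embeds over $K_0$ into an algebraically closed differential extension of $M$ with constants $\cc$. Inside that extension we obtain a tower of algebraically closed differential fields
\begin{equation}
K=F_0\subset F_1\subset\dots\subset F_s\ni\psi.
\end{equation}
Each step $F\subset\hat F$ is of one of two kinds.

In an \emph{integration step}, $\hat F=\overline{F(y)}$ with $y'\in F$. Then $\Omega_{\hat F/F}$ is spanned by the horizontal element $\dd y$.

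In a \emph{holonomic step}, $\hat F$ is the algebraic closure of the field generated over $F$ by the solutions $z_1,\dots,z_k$ of \eqref{impl} and the entries of $Y=Y(z(x))$. Here $Y$ is a matrix as in \eqref{holo} having the $\Phi_i$ among its entries. Differentiating \eqref{impl} shows that this is a differential field. We regard $A$ as a flat matrix with entries in $\Omega_{\hat F}$, and define $\omega$ by
\begin{equation}\label{omega}
\dd Y=AY+Y\omega .
\end{equation}
Note that $\dd Y$ now means the K\"ahler differential of $Y(z(x))$, so $\omega$ need not vanish. The chain rule gives $\omega(\partial)=0$. Applying $\dd$ to \eqref{omega} gives
\begin{equation}\label{curv}
(\dd A-A\wedge A)Y+Y(\dd\omega+\omega\wedge\omega)=0.
\end{equation}
Therefore
\begin{equation}\label{MC}
\dd\omega=-\omega\wedge\omega,\qquad \omega(\partial)=0,\qquad\omega'=0.
\end{equation}
The entry $\Phi_i(z(x))$ of $Y$ is zero. So by \eqref{omega} the form $\sum_j\partial_j\Phi_i\,\dd z_j$ is a combination of the entries of $\omega$. By the Jacobian condition, the same holds in $\Omega_{\hat F/F}$ for $\dd z_1,\dots,\dd z_k$, and then for $\dd Y$. Thus the entries of $\omega$ span $\Omega_{\hat F/F}$.

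In both cases $\Omega_{\hat F/F}$ has a finite horizontal basis. By \eqref{exact} and Lemma \ref{base},
\begin{equation}\label{allnil}
\Omega_{F_i/K}\text{ is unipotent and }\Omega_{F_i}\text{ is nil for every }i.
\end{equation}

\subsection{The step at which the solutions appear}\label{critical}

\begin{lemma}\label{step}
Let $F\subset\hat F$ be a step of the tower. Suppose that $L-\lambda$ is irreducible over $F$ but not over $\hat F$. Then the step is holonomic, and there is a Lax form for $V-\lambda$ with entries in $\Omega_F$.
\end{lemma}

\begin{proof}
Let $\fg$ be the complex Lie algebra of derivations of $\hat F$ that vanish on $F$ and commute with $\partial$. By \eqref{contr}, the derivations dual to a horizontal basis of $\Omega_{\hat F/F}$ form a basis of $\fg$. Hence an element of $\hat F$ killed by $\fg$ lies in $F$, and a 1-form vanishing on $\fg$ lies in $\hat F\otimes\Omega_F$. On $\hat F\otimes\Omega_F$ we have $\cL_D=D\otimes1$ for $D\in\fg$.

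\emph{Action on solutions.} Let $\sigma\in\hat F\setminus F$ solve $\sigma'+\sigma^2=V-\lambda$. Choose $D_0\in\fg$ with $D_0\sigma\neq0$. Then $(D_0\sigma)'=-2\sigma D_0\sigma$, so $\phi:=(D_0\sigma)^{-1/2}$ satisfies $\phi'=\sigma\phi$. Both $\phi$ and $D_0\phi$ solve \eqref{eigen}, and $(D_0\phi/\phi)'=\phi^{-2}$. So there is a fundamental matrix $\Psi\in SL_2(\hat F)$ of the system.

The formula $D\Psi=\Psi\pi(D)$ defines a homomorphism $\pi:\fg\to\fsl(\cc)$. If it were not surjective, its image would have a common eigenvector. The logarithmic derivative of the corresponding solution would be killed by $\fg$, and would thus lie in $F$. This is excluded, so $\pi$ is surjective. In particular $\dim\fg\ge3$, and the step is holonomic.

\emph{A larger Lie algebra.} Write $\omega=\sum_a e_a\omega^a$, where the $\omega^a$ are a $\cc$-basis of the span of the entries of $\omega$. The constant matrices $e_a$ are linearly independent. Let $\fh$ be their span. The $\omega^a$ are horizontal, so they are linearly independent over $\hat F$. Now
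\[
\sum_ae_a\,\dd\omega^a=-\sum_{a<b}[e_a,e_b]\,\omega^a\wedge\omega^b
\]
shows that $\fh$ is a Lie algebra. For $D\in\fg$ the matrix $\omega(D)$ is constant, by \eqref{contr}. By \eqref{MC}, the map $D\mapsto\omega(D)$ is a homomorphism. It is injective because the entries of $\omega$ span $\Omega_{\hat F/F}$. We use it to regard $\fg$ as a subalgebra of $\fh$. Again by \eqref{MC},
\begin{equation}\label{ad}
\cL_D\omega=-[\omega(D),\omega].
\end{equation}

We claim that each $D\in\fg$ acts nilpotently on $\fh/\fg$. Let $\bar\omega$ be the image of $\omega$ in $(\fh/\fg)\otimes\Omega_{\hat F}$. Its components are horizontal, linearly independent, and vanish on $\fg$. By Lemma \ref{base} and \eqref{allnil} they lie in $\hat F\otimes N_r$ for a unipotent submodule $N_r\subset\Omega_F$, with a flag $0=N_0\subset\dots\subset N_r$. A horizontal element of $\hat F\otimes N_j$ has a constant coefficient on the horizontal generator of $N_j/N_{j-1}$. Hence $D\otimes1$ maps it to a horizontal element of $\hat F\otimes N_{j-1}$. So $\cL_D^r\bar\omega=0$, and the claim follows from \eqref{ad}.

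\emph{The Lax form.} By Lemma \ref{Lie}, $\pi$ extends to a homomorphism $\tilde\pi:\fh\to\fsl(\cc)$. Put $\eta:=\tilde\pi(\omega)$ and define $\cA$ by
\begin{equation}\label{defA}
\dd\Psi=\cA\Psi+\Psi\eta .
\end{equation}
We have $\dd\eta=-\eta\wedge\eta$. So $\cA$ is flat, by the computation \eqref{curv}. It is traceless, and $\cA(\partial)=U[V-\lambda]$ because $\eta(\partial)=0$.

For $D\in\fg$ we have $\eta(D)=\pi(D)$, so $\cA(D)=0$. Thus the entries of $\cA$ lie in $\hat F\otimes\Omega_F$. Moreover $\cL_D\cA=\iota_D(\cA\wedge\cA)=0$, so they lie in $\Omega_F$.
\end{proof}

\subsection{Descent to the field of the potential}

\begin{proof}[Proof of Prop. \ref{P1}]
Let $K$ be as in Sect. \ref{tower}. Choose $\lambda$ with a solution in closed form, outside the countable exceptional sets of Lemma \ref{fg}(4) and of Lemma \ref{transfer} with $S=\{V\}$. Then $L-\lambda$ is irreducible over $F_0$ but not over $F_s$. Let $F$ be the last field of the tower over which it is irreducible. Lemma \ref{step} and \eqref{theta} give $\theta\in\Omega_F$ with
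\[
\cB_\lambda\theta=-2\dd V.
\]

The image of $\theta$ in $\Omega_{F/K}$ is killed by $\cB_\lambda$. It vanishes by \eqref{allnil} and Lemma \ref{unique}. So $\theta\in F\otimes_K\Omega_K$. Next consider
\[
\dd\otimes1:F\otimes_K\Omega_K\to\Omega_{F/K}\otimes_K\Omega_K .
\]
This map commutes with $\cB_\lambda$ and kills $\dd V$. Its target has a finite filtration with quotients $F\otimes_K\Omega_K$, so it is nil. By Lemma \ref{unique}, $(\dd\otimes1)\theta=0$. As $K$ is algebraically closed, this means that $\theta\in\Omega_K$.

Apply $\jmath$ from Lemma \ref{transfer}, and then the normalized trace from a finite extension of $K(E)$ down to $K(E)$. We obtain a solution, again denoted $\theta$, of
\begin{equation}\label{BE}
\cB_E\theta=-2\dd V,\qquad\theta\in K(E)\otimes_K\Omega_K .
\end{equation}
By Lemma \ref{fg}(1), $\theta\in\cc(E)\otimes_\cc\Omega_K$. Now apply Lemma \ref{fg}(2) over the field $\cc\langle V\rangle$ to the module $\Omega_K/\Omega_{\cc\langle V\rangle}$. It gives $\theta\in\cc(E)\otimes_\cc\Omega_{\cc\langle V\rangle}$.

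It remains to check that $\cA:=\cA[V-E,\theta]$ is a Lax form. Contracting \eqref{BE} with $\partial$ gives $\cB_E(\theta(\partial))=-2V'=\cB_E1$. So $\theta(\partial)=1$ by Lemma \ref{fg}(2), and $\cA(\partial)=U:=U[V-E]$.

By \eqref{lax}, the traceless matrix $C:=\dd\cA-\cA\wedge\cA$ satisfies $C'=[U,C]$. As in \eqref{Aq} and \eqref{theta}, $C$ is determined by its upper right entry, and this entry is killed by $\cB_E$. Lemma \ref{fg}(2) for the module $\Lambda^2\Omega_{\cc\langle V\rangle}$ gives $C=0$.
\end{proof}

\section{From a Lax form to an algebraic Hamiltonian}\label{second}

In this section $F:=\cc\langle V\rangle$, $K:=\bar F$ and $\KK:=\overline{K(E)}$. We assume that $L$ is not finite-gap, and that $\cA$ is a Lax form for $V-E$ with entries in $\cc(E)\otimes_\cc\Omega_F$.

\begin{proposition}\label{P2}
Finitely many Darboux transformations with superpotentials in $F$ turn $L$ into an algebraic Hamiltonian.
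\end{proposition}

\subsection{Slopes}\label{slopes}

Fix a Puiseux expansion as in Sect. \ref{indet} and a derivation $D$ of $K$. For a matrix $M$ over $\KK$, let $\nu(M)$ be the minimum of $\nu$ over its entries. Define $M_0:=1$ and $M_{n+1}:=DM_n+M_nM$, so that $D\Psi=M\Psi$ implies $D^n\Psi=M_n\Psi$. The \emph{slope} of $M$ is
\[
s_D(M):=\max\Big(0,\ \limsup_{n\to\infty}\frac{-\nu(M_n)}n\Big).
\]
It has two properties.
\begin{enumerate}
\item[(S1)] It does not change when $M$ is replaced by $(DG)G^{-1}+GMG^{-1}$. Indeed, $M_n$ is then replaced by $\sum_j\binom nj(D^{n-j}G)M_jG^{-1}$. By \eqref{val} the slope does not increase, and we can also use $G^{-1}$.
\item[(S2)] If $s\ge0$ and $\nu(M)\ge-s$, then $s_D(M)\le s$. If $s>0$ and the coefficient $M_*$ of $\epsilon^{-s}$ in $M$ is invertible, then $s_D(M)=s$. Indeed, $M_n$ then begins with $\epsilon^{-ns}M_*^n$.
\end{enumerate}
If $\nu(q)<0$, we can apply (S2) to $U[q]$ after conjugating it by $\mathrm{diag}(1,\epsilon^{-\nu(q)/2})$. Thus in all cases
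\begin{equation}\label{slopeU}
s_\partial\big(U[q]\big)=\max\big(0,-\tfrac12\nu(q)\big).
\end{equation}

\subsection{Reduction to one variable}

\begin{lemma}\label{curve}
There exist $G\in SL_2(\KK)$ and $P,z\in\KK$ with $z'\neq0$ such that
\begin{equation}\label{A1}
G\cdot\cA=\cA_1:=\cA[P,\vartheta],\qquad \vartheta:=\frac{\dd z}{z'},
\end{equation}
and $\cA_1$ is a Lax form for $P$.
\end{lemma}

\begin{proof}
Write the entries of $\cA$ as finite sums of terms $r(E)f\,\dd g$, with $r\in\cc(E)$ and $f,g\in F$. The finitely many $f$ and $g$ generate the function field of a projective manifold $X$, with $\cc(X)\subset F$. For all but finitely many $\lambda$, setting $E=\lambda$ gives a flat matrix $\cA|_\lambda$ of rational 1-forms on $X$. These matrices are all holomorphic on one Zariski open set $X^\circ$. We apply Thm \ref{LPT} to each of them.

In case (i), contraction with $\partial$ shows that $L-\lambda$ is not irreducible over $F$. By Lemma \ref{fg}(4) this happens for countably many $\lambda$ at most.

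Suppose that case (iii) occurs for uncountably many $\lambda$. The group $\pi_1(X^\circ)$ is finitely generated, so it has only countably many homomorphisms to $PGL_2(\bar\qq)$. Hence uncountably many $\cA|_\lambda$ are gauge equivalent over $K$ to a single $\cA|_{\lambda_0}$. Contract with $\partial$ and apply Lemma \ref{transfer} with $S=\{V,\lambda_0\}$. We find that $U[V-E]$ and $U[V-\lambda_0]$ are gauge equivalent over $\KK$. This is impossible, because their slopes at $E=\infty$ are $\frac12$ and $0$.

So case (ii) occurs for uncountably many $\lambda$. Apply Lemma \ref{transfer}, with $S$ consisting of the elements $f,g$ and the coefficients of the functions $r$. Then $\jmath(\cA|_\lambda)=\cA$. We conclude that a gauge transformation in $SL_2(\KK)$ brings $\cA$ to the form $B\,\dd z$, with $z$ and the entries of $B$ in $\KK$.

Let $\beta$ be the upper right entry of $Bz'$. It is nonzero, since otherwise $\partial-U[V-E]$ would have an invariant line over $\KK$, contrary to Lemma \ref{fg}(3). We pass from the unknown vector $(\Psi_1,\Psi_2)$ to $(\phi,\phi')$, where $\phi:=\beta^{-1/2}\Psi_1$. This is a lower triangular gauge transformation with diagonal $(\beta^{-1/2},\beta^{1/2})$. It brings $Bz'$ to the form $U[P]$. It divides the upper right entry of $B\,\dd z$ by $\beta$, which gives $\dd z/z'$. Now \eqref{A1} follows from \eqref{Aq}.
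\end{proof}

The function $z$ may depend on the energy in a complicated way. Nevertheless, by \eqref{val}, we have $\nu(\vartheta(D))=\nu(Dz)-\nu(z')\ge0$ for every expansion and every derivation $D$ of $K$. By \eqref{contr} the same bound holds for $\vartheta'$ and $\vartheta''$. So the entries of $\cA_1(D)$ satisfy
\begin{equation}\label{bound}
\nu\ge\begin{pmatrix}0&0\\ \min\big(0,\nu(P)\big)&0\end{pmatrix}.
\end{equation}
Moreover, $U[P]$ and $U[V-E]$ have equal slopes. By \eqref{slopeU},
\begin{equation}\label{nuP}
\nu(P)\ge0\ \text{ at every }\lambda\in\cc,\qquad \nu(P)=-1\ \text{ at }\infty .
\end{equation}

\subsection{Removal of the poles}

\begin{proof}[Proof of Prop. \ref{P2}]
\emph{Finite poles.} Let $\lambda\in\cc$ be a pole of $\cA$. Put $\epsilon=E-\lambda$, and let $\cO\subset F(E)$ be the ring of functions regular at $\lambda$. By an \emph{invariant lattice} we mean an $\cO$-module that lies between $\epsilon^k\cO^2$ and $\epsilon^{-k}\cO^2$ for some $k$, and is preserved by $D-\cA(D)$ for all derivations $D$ of $F$. By \eqref{bound} and \eqref{nuP},
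\[
\Lambda:=\{v\in F(E)^2\ :\ \nu(Gv)\ge0\}
\]
is an invariant lattice.

Multiplying $\Lambda$ by a power of $\epsilon$, we may assume that $\Lambda\subset\cO^2$ and $\Lambda\not\subset\epsilon\cO^2$. Put $m:=\dim_F\cO^2/\Lambda$. If $m=0$, then $\cO^2$ is invariant and $\cA$ has no pole at $\lambda$.

Let $m>0$. By Nakayama's lemma, the image of $\Lambda$ in $\cO^2/\epsilon\cO^2=F^2$ is a line. It is invariant under $\partial-U[V-\lambda]$. So it is spanned by $(1,w)$, where $w\in F$ and $w'+w^2=V-\lambda$. The Darboux transformation with superpotential $w$ acts on $(\psi,\psi')$ by the matrix
\begin{equation}\label{T}
T=\begin{pmatrix}-w&1\\w^2-\epsilon&-w\end{pmatrix},\qquad \det T=\epsilon .
\end{equation}
Thus $T\cdot\cA$ is a Lax form for $V-2w'-E$. Its entries lie in $\cc(E)\otimes_\cc\Omega_F$, and it has no new poles in $\cc\setminus\{\lambda\}$.

The matrix $T$ sends $(1,w)$ to $(0,-\epsilon)$, so $T\Lambda\subset\epsilon\cO^2$. Hence $\epsilon^{-1}T\Lambda$ is an invariant lattice for $T\cdot\cA$ contained in $\cO^2$. Its codimension is $m+1-2=m-1$. After at most $m$ such steps the pole at $\lambda$ is gone.

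We treat the finitely many poles in turn. We obtain a Darboux transform $\tilde V\in F$ of $V$, and a Lax form $\tilde\cA=\cA[\tilde V-E,\tilde\theta]$ that is gauge equivalent to $\cA_1$. Here $\tilde\theta$ is a nonzero polynomial in $E$ with coefficients in $\Omega_F$.

\emph{The point at infinity.} Let $\theta_*E^n$ be the leading term of $\tilde\theta$. Choose a derivation $D$ of $F$ with $\theta_*(D)\neq0$. Put $\epsilon=1/E$ and conjugate by $\mathrm{diag}(1,\epsilon^{1/2})$. Then $\tilde\cA(D)$ begins with
\[
\epsilon^{-n-\frac12}\,\theta_*(D)\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
So its slope is $n+\frac12$. After the same conjugation, $\cA_1(D)$ has $\nu\ge-\frac12$, by \eqref{bound} and \eqref{nuP}. Now (S1) and (S2) force $n=0$.

Thus $\tilde\theta$ does not depend on $E$. Equation \eqref{theta} with $q=\tilde V-E$ splits into
\[
\tilde\theta'=0,\qquad \dd\tilde V=\tilde V'\tilde\theta .
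\]
Differentiating, we get $\dd\tilde V'=\tilde V''\tilde\theta$. So $\dd\tilde V\wedge\dd\tilde V'=0$, and $\tilde V$ is algebraic by \eqref{algcrit}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Thm \ref{main}]
By Props \ref{P1} and \ref{P2}, condition (1) implies (3) together with the last statement of the theorem. Clearly (2) implies (1).

Note that one nonzero solution $\psi$ in closed form gives all of them, the second being $\psi\int\psi^{-2}$.

Let $L$ be finite-gap, with $\sum_{i=0}^{n+1}c_iR_{n+1-i}=0$, $c_i\in\cc$ and $c_0=1$. The elements $b_j:=\sum_{i\le j}c_iR_{j-i}$ satisfy \eqref{rec}. So $\cB_E$ kills a nonzero polynomial in $E$ over $\cc\langle V\rangle$. Divide it by the largest possible power of $E-\lambda$ and set $E=\lambda$. We get $r\neq0$ with $\cB_\lambda r=0$. With $\sigma$ as in \eqref{sigma}, $\exp\int\sigma$ is a solution in closed form over $\{V\}$.

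Let $L$ be a Darboux transform of an algebraic Hamiltonian with potential $\tilde V$. By \eqref{SL}, the eigenfunctions of the latter are holonomic functions of $\tilde V$, or elementary functions of $x$ if $\tilde V$ is constant. Each intertwiner has a one-dimensional kernel, so it produces a nonzero solution in closed form for the next Hamiltonian in the chain. Thus, for every $\lambda$, all solutions of \eqref{eigen} have a closed form over the finite set consisting of $V$ and the superpotentials.

This proves that (3) implies (1). When the superpotentials lie in $\cc\langle V\rangle$ it proves (2). So (1) implies (2).
\end{proof}

\section{Applications}\label{appl}

\subsection{Meromorphic potentials}

\begin{proof}[Proof of Cor. \ref{mero}]
Let $L$ be exactly solvable and not finite-gap. The algebraic potential $\tilde V$ lies in $\cc\langle V\rangle$, so it is meromorphic on $\cc$. By a classical theorem of Briot--Bouquet and Weierstrass (see \cite{ELN}), a meromorphic function on $\cc$ that is algebraically dependent with its derivative is rational, rational in $\e^{ax}$, or elliptic. Conversely, all these functions are algebraic potentials.
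\end{proof}

\subsection{A free coupling constant}

\begin{proof}[Proof of Cor. \ref{coupling}]
If $W$ is algebraic, then so is $\kappa W$. For the converse we may assume that $W$ is not constant. Let $K:=\overline{\cc\langle W\rangle}$. By Lemma \ref{transfer} we can choose $\kappa$ for which $\kappa W$ is exactly solvable, together with $\jmath$ fixing $W$ and sending $\kappa$ to $E$. So in this proof $E$ is the coupling constant. We expand at $E=\infty$.

Suppose that $\kappa W$ is finite-gap. Applying $\jmath$, we get a nontrivial linear relation over $\overline{\cc(E)}$ between the $R_j$ of the potential $EW$. By \eqref{GD}, its leading coefficient is a nontrivial polynomial equation for $W$ over $\cc$. This is impossible.

So Thm \ref{main} gives a chain of Darboux transformations inside $K$. After applying $\jmath$ it reads
\[
V_0=EW,\quad w_j'+w_j^2=V_j-\lambda_j,\quad V_{j+1}=V_j-2w_j',\quad \dd V_r\wedge\dd V_r'=0,
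\]
with $w_j\in\KK$ and $\lambda_j\in\overline{\cc(E)}$.

Assume that $V_j$ begins with $EW$. Since $W$ is not constant, $\nu(V_j-\lambda_j)\le-1$, and so $\nu(w_j)\le-\frac12$. From $w_j''+2w_jw_j'=V_j'$ and \eqref{val} we get
\[
\nu(w_j')=-1-\nu(w_j)\ge-\tfrac12 .
\]
Hence $V_{j+1}$ also begins with $EW$. The leading coefficient of $\dd V_r\wedge\dd V_r'=0$ is therefore $\dd W\wedge\dd W'=0$.
\end{proof}

\subsection{Potentials that are not exactly solvable}

\begin{proof}[Proof of Cor. \ref{examples}]
For the six potentials take, in order,
\[
g=\e^{-x},\quad \e^{-x^2},\quad\log x,\quad x^\alpha,\quad\e^{\ii x},\quad\e^{\ii x}.
\]
Put $k:=\cc(x)$ in the first five cases and $k:=\cc(\e^{\ii\alpha x})$ in the last. Then $g$ is transcendental over $k$ and $g'\in k+kg$. So differentiation in $k(g)$ does not raise the degree in $g$. In each case $V$ has degree $1$.

By \eqref{GD}, $R_j$ has degree $j$, so $L$ is not finite-gap. For $w\in k(g)$, the degree of $w'+w^2$ is either even or nonpositive. So $L$ has no Darboux transformation with a superpotential in $\cc\langle V\rangle$. Finally, $\cc\langle V\rangle$ has transcendence degree $2$, whereas for an algebraic potential it has transcendence degree at most $1$. The claim follows from Thm \ref{main}.
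\end{proof}

\subsection{Prescribed special functions}

\begin{proof}[Proof of Thm \ref{typeS}]
Discard the countably many $\lambda\in\Sigma$ for which $L-\lambda$ is not irreducible over the field $K$ of Sect. \ref{tower}. Discard also the energies of the Darboux transformations.

We treat $\e^z$ as a solution of $f''=f$. In each holonomic step we may then use block diagonal matrices
\[
Y=\bigoplus_jY_j,\qquad A=\bigoplus_jA_j,\qquad A_j=U[Q_j(z_j)]\,\dd z_j,\qquad\det Y_j=1,
\]
where the arguments $z_j$ may repeat. The $\Phi_i$ are now polynomials in $z$ and in the entries of $Y$. Taking their differentials shows, as before, that the entries of $\omega=\bigoplus_j\omega_j$ span $\Omega_{\hat F/F}$. So the proof of Lemma \ref{step} applies, with $\fh\subset\bigoplus_j\fsl(\cc)$. We keep its notation.

Let $\mathfrak k_j\subset\fh$ be the kernel of the $j$th projection. Each $\tilde\pi(\mathfrak k_j)$ is an ideal of $\fsl(\cc)$. The iterated commutator of all the $\mathfrak k_j$ lies in $\bigcap_j\mathfrak k_j=0$. Since $\fsl(\cc)$ is simple, $\tilde\pi(\mathfrak k_j)=0$ for some $j$. So $\tilde\pi$ is the $j$th projection followed by an automorphism of $\fsl(\cc)$, which is inner. After multiplying $Y_j$ on the right by a constant matrix, we have $\eta=\omega_j$. Put $z:=z_j$.

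Let $T$ be the product of the matrices \eqref{T} leading from $L$ to $\tilde L$, taken at $E=\lambda$. It is invertible over $F$, so $\tilde L-\lambda$ is irreducible over $F$. In particular $\tilde V$ is not constant. Both $T\cdot\cA$ and $U[\tilde V-\lambda]\,\dd\tilde V/\tilde V'$ are Lax forms for $\tilde V-\lambda$ with entries in $\Omega_F$. They coincide by \eqref{Aq}, \eqref{theta} and Lemma \ref{unique}. By \eqref{omega} and \eqref{defA}, the matrix $G:=T\Psi Y_j^{-1}$ therefore satisfies
\begin{equation}\label{dG}
\dd G=U[\tilde V-\lambda]\,G\,\frac{\dd\tilde V}{\tilde V'}-G\,U[Q_j(z)]\,\dd z .
\end{equation}
Hence the entries of $G$ are algebraic over $\cc(\tilde V,z)$.

Suppose that $\tilde V$ and $z$ are algebraically independent. Regard $G$ as an algebraic function of these two variables, and give $z$ a generic complex value. By \eqref{dG} we get a fundamental matrix for $\tilde L-\lambda$ that is algebraic in $\tilde V$. This contradicts irreducibility.

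So $z$ and $G$ are algebraic over $\cc(\tilde V)$. Contracting \eqref{dG} with $\partial$ shows that $G$ maps the vectors $(f(z),f'(z))$, where $f''=Q_jf$, bijectively onto the solutions of the system for $\tilde L-\lambda$. The first row of $G$ gives \eqref{ansatz}. The equation cannot be $f''=f$, since $(a+b)\e^z$ has an algebraic logarithmic derivative. So it belongs to $\cS$.
\end{proof}

\appendix

\section{A lemma on Lie algebras}\label{appLie}

\begin{lemma}\label{Lie}
Let $\fg\subset\fh$ be finite-dimensional complex Lie algebras. Suppose that every element of $\fg$ acts nilpotently on $\fh/\fg$. Then every surjective homomorphism $\pi:\fg\to\fsl(\cc)$ extends to $\fh$.
\end{lemma}

\begin{proof}
By Levi's theorem, $\pi$ maps some subalgebra $\mathfrak s\subset\fg$ isomorphically onto $\fsl(\cc)$. It acts on $\fh/\fg$ by nilpotent operators, hence trivially. So $\mathfrak m:=[\mathfrak s,\fh]$ lies in $\fg$.

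By complete reducibility, $\fh=\mathfrak c\oplus\mathfrak m$, where $\mathfrak c$ is the centralizer of $\mathfrak s$. We have $[\mathfrak c,\mathfrak m]\subset\mathfrak m$. Therefore the subalgebra $\mathfrak i$ generated by $\mathfrak m$ is an ideal of $\fh$, and $\mathfrak s\subset\mathfrak i\subset\fg$.

The radical $\mathfrak r$ of $\mathfrak i$ is preserved by $\fh$ and killed by $\pi$. The algebra $\fh$ acts on the semisimple algebra $\mathfrak i/\mathfrak r$ by derivations, and these are inner. This gives a homomorphism $\fh\to\mathfrak i/\mathfrak r$. Let $\tilde\pi$ be its composition with $\pi$. Then
\[
[\tilde\pi(\xi),\pi(\zeta)]=\pi([\xi,\zeta]),\qquad\xi\in\fh,\ \zeta\in\mathfrak i .
\]
Since $\pi(\mathfrak i)=\fsl(\cc)$ has trivial center, $\tilde\pi=\pi$ on $\fg$.
\end{proof}

\section{Flat connections of rank two}\label{appLPT}

Theorem E of \cite{LPT}, which extends \cite{CS}, divides flat meromorphic $\fsl$-connections on a projective manifold into three classes. Up to projective birational equivalence, such a connection becomes diagonal or unipotent on a generically finite cover, or is pulled back from a curve, or has regular singularities and comes from a tautological representation of a polydisk Shimura modular orbifold. The tautological representations are defined over number fields. We need only the following consequence.

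\begin{theorem}[Loray--Pereira--Touzet]\label{LPT}
Let $\cA$ be a flat traceless $2\times2$ matrix of rational 1-forms on a complex projective manifold $X$. Suppose that $\cA$ is holomorphic on a nonempty Zariski open set $X^\circ$, and put $k:=\overline{\cc(X)}$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $G\cdot\cA$ is triangular for some $G\in SL_2(k)$.
\item[(ii)] $G\cdot\cA=B\,\dd z$ for some $G\in SL_2(k)$, $z\in k$ and $B\in\fsl(k)$.
\item[(iii)] The connection $\dd-\cA$ has regular singularities, and its projective monodromy $\pi_1(X^\circ)\to PGL_2(\cc)$ is conjugate to a representation in $PGL_2(\bar\qq)$.
\end{enumerate}
\end{theorem}

In case (iii) we also use the Riemann--Hilbert correspondence \cite{De}. Two connections with regular singularities and conjugate projective monodromies are related by a gauge transformation in $PGL_2(\cc(X))$. After extracting a square root of the determinant, they are related by one in $SL_2(k)$.

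\end{document}
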